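\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tom}{\tilde{\omega}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Area}{Area}

\title[A square root codimension bound]{A square root codimension bound for generic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

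\begin{abstract}
A closed $F$-stable shrinking surface of genus $\gamma$, in a Euclidean space of any dimension, lies in a linear subspace of dimension at most $C\sqrt{1+\gamma}$ and has entropy at most $C\,(1+\gamma)$. Here $C$ is universal. The earlier dimension bound of Colding and Minicozzi was linear in the genus and required the ambient dimension to be large compared with the entropy.
\end{abstract}

\maketitle

\section{Introduction}

A singularity of mean curvature flow is modeled on a \emph{shrinker}, a submanifold of $\RR^N$ with $\bH=\frac12\,x^{\perp}$. Shrinking surfaces are the critical points of the Gaussian area
\begin{align}
F(\Sigma)=\frac{1}{4\pi}\int_\Sigma \e^{-\frac{|x|^2}{4}}\,dv\,.
\end{align}
The entropy $\lambda(\Sigma)=\sup_{c,x_0}F(c\,\Sigma+x_0)$ of a shrinker equals $F(\Sigma)$. A closed shrinker that survives perturbation is \emph{$F$-stable}: the second variation of $F$ is nonnegative on the normal fields orthogonal to $\bH$ and to the translations, \cite{CM1}; cf.\ \cite{ALW}, \cite{LL}.

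Colding and Minicozzi proved in \cite{CM2} that if $\Sigma^2\subset\RR^N$ is a closed $F$-stable shrinker of genus $\gamma$ and $N\geq C\,\lambda(\Sigma)$, then both $\lambda(\Sigma)$ and the dimension of the linear span of $\Sigma$ are at most $C\,(1+\gamma)$. We drop the assumption on $N$ and replace the dimension bound by its square root.

\begin{Thm}\label{t:main}
There is a universal constant $C$ with the following property. If $\Sigma^2\subset\RR^N$ is a closed $F$-stable shrinker of genus $\gamma$ and $\cV$ is its linear span, then
\begin{align}
\lambda(\Sigma)&\leq C\,(1+\gamma)\,,\label{e:main1}\\
\dim\cV&\leq C\,\sqrt{1+\gamma}\,.\label{e:main2}
\end{align}
\end{Thm}

The surface is connected and immersed. Nothing is assumed about its curvature or diameter. It may be non-orientable, in which case $\gamma$ is the number of cross-caps.

The main point is \eqref{e:main2}; the bound \eqref{e:main1} needs only a short addition to the argument of \cite{CM2}. Without stability, $\dim\cV\leq C\,\lambda$ by \cite{CM3}, and Wang, \cite{W}, recently obtained $\dim\cV\leq\frac{27}{4}\lambda-3$ for closed embedded surfaces. The coordinates are eigenfunctions of the drift Laplacian, so \eqref{e:main2} should also be compared with bounds for the multiplicity of the first eigenvalue of a surface. The bound in \cite{Se} is linear in the genus, and \cite{LM} gains logarithmic factors under assumptions on curvature and injectivity radius.

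We do not know whether \eqref{e:main2} is sharp. An absolute bound is possible, and we know of no closed example other than the round sphere. There is, however, a non-compact $F$-stable M\"obius band in $\RR^4$, \cite{BLZ}.

The proof uses the variations $\phi\,V^\perp$ from \cite{CM2}, where $V\in\RR^N$ and $\phi$ is now a linear function. The second variation is then a quadratic form on a space of dimension $N^2$, and its trace in $V$ vanishes. If we interchange $V$ and $V'$ in the second variation of the pair $\phi\,V^\perp$, $\phi'\,V'^\perp$, we get the form of $1-\Delta_1$, where $\Delta_1$ is the Gaussian Hodge Laplacian on one-forms. A lemma in linear algebra shows that if the first form has few negative directions, then the second has on the order of $N^2$ positive directions. We count these by the genus in Section \ref{s:forms}. The count holds only up to an error term, which is absorbed by a second family of variations in Section \ref{s:var}. The $N$ negative directions coming from translations are removed in Section \ref{s:trans}. For hypersurfaces, a different comparison between the second variation and $\Delta_1$ appears in \cite{IRS}.

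Stability persists when $\RR^N$ is replaced by $\cV$. Thus, from now on, $\Sigma$ is as in Theorem \ref{t:main}, $\lambda=\lambda(\Sigma)\geq1$ and $N=\dim\cV\geq3$. The constants $c,C>0$ are universal unless a dependence is shown.

\section{Shrinkers}

Put $f=\frac{|x|^2}{4}$. Let $g$, $dv$ and $K$ be the metric, area element and Gauss curvature of $\Sigma$. \emph{Integrals with no measure shown, and $L^2$ norms, refer to the probability measure $(4\pi\lambda)^{-1}\e^{-f}dv$.} The drift Laplacian is $\cL=\Delta-\nabla_{\nabla f}$.

Let $P$ be the projection $V\mapsto V^T$ and $A$ the second fundamental form, so that $\tr A=-\bH=-\frac12x^\perp$ and $|dP|^2=2|A|^2$. Write $A^w=\langle A,w\rangle$ and $A^2_{kl}=\sum_i\langle A_{ki},A_{li}\rangle$. The following equations are standard; see \cite{CM2}.
\begin{gather}
\cL x=-\tfrac12x\,,\qquad \nabla^\perp V^\perp=-A(V^T,\cdot)\,,\qquad\nabla^\perp x^\perp=-A(x^T,\cdot)\,,\label{e:basic}\\
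\nabla x^T=g+A^x\,,\qquad A^2=-Kg-\tfrac12A^x\,,\qquad\langle A,\cL A\rangle\geq-C|A|^4\,.\label{e:gauss}
\end{gather}
The last two are the Gauss equation and Simons' inequality. From $\cL|x|^2=4-|x|^2$ we get $\int|x|^2=4$ and $\int|x|^4\leq32$. The definition of entropy gives $\Area(B_r\cap\Sigma)\leq C\lambda r^2$. Since $\Sigma$ is real analytic and closed, $x^\perp\neq0$ almost everywhere.

We will use the spectral counting bound of \cite{CM3}: for each $t>0$,
\begin{align}\label{e:count}
\text{$-\cL$ has at most $C(t)\,\lambda$ eigenvalues in $[0,t]$, with multiplicity.}
\end{align}
The linear functions restrict to an $N$-dimensional space $\cE$ of eigenfunctions with eigenvalue $\frac12$. In particular, $N\leq C\lambda$.

\subsection{Stability}
The second variation of $F$ in a normal direction $u$ is a positive multiple of
\begin{align}
Q(u)=-\int\langle u,Lu\rangle=\int|\nabla^\perp u|^2-|A^u|^2-\tfrac12|u|^2\,.
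\end{align}
We use the same letter for a quadratic form and its symmetric bilinear form. Recall from \cite{CM2} that $Lx^\perp=x^\perp$ and $LV^\perp=\frac12V^\perp$, and that for any function $\phi$
\begin{align}\label{e:Qphi}
Q(\phi V^\perp)=\int\left(|\nabla\phi|^2-\tfrac12\phi^2\right)|V^\perp|^2\,,\quad
Q(\phi x^\perp)=\int\left(|\nabla\phi|^2-\phi^2\right)|x^\perp|^2\,.
\end{align}
Let $\cU$ be the span of $x^\perp$ and the fields $V^\perp$. Stability says that $Q\geq0$ on the $L^2$-orthogonal complement of $\cU$.

For maps from $\Sigma$ to any Euclidean space, define the dual norms
\begin{align}
\|w\|_{\cH}^2=\int|dw|^2+(1+|A|^2)|w|^2\,,\qquad\|\Phi\|_*=\sup_{\|w\|_\cH\leq1}\int\langle\Phi,w\rangle\,.
\end{align}
The square of either norm is additive over orthonormal components.

\begin{Lem}\label{l:stab}
On a subspace of codimension at most $4$ in the smooth normal fields,
\begin{align}
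\tfrac14\,\|Lu\|_*^2\leq Q(u)+2\,\Big|\int u\,\Big|^2\,.
\end{align}
\end{Lem}

\begin{proof}
Let $E_j$ be an orthonormal eigenbasis of $\int P$, with eigenvalues $t_j$. The fields $x^\perp,E_1^\perp,\dots,E_N^\perp$ are $L^2$-orthogonal and $\|E_j^\perp\|_{L^2}^2=1-t_j$. Since $\sum t_j=2$, at most three $t_j$ exceed $\frac12$. Take $u$ orthogonal to $x^\perp$ and to the corresponding $E_j^\perp$.

Write $u=u'+u''$ with $u'\perp\cU$ and $u''\in\cU$. Then
\begin{align*}
Lu''=\tfrac12u''\,,\qquad\|u''\|_{L^2}^2\leq2\,\Big|\int u\,\Big|^2\,,\qquad Q(u')=Q(u)+\tfrac12\|u''\|_{L^2}^2\,.
\end{align*}
Given $w:\Sigma\to\RR^N$, let $w'$ be the part of $w^\perp$ orthogonal to $\cU$. Since $\nabla^\perp w^\perp=(dw)^\perp-A(w^T,\cdot)$, we have $Q(w')\leq Q(w^\perp)+\|w\|_{L^2}^2\leq2\|w\|_\cH^2$. Moreover,
\begin{align*}
\int\langle Lu,w\rangle=-Q(u',w')+\tfrac12\int\langle u'',w\rangle\,.
\end{align*}
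By stability, the Cauchy-Schwarz inequality applies to $Q(u',w')$. Hence $\|Lu\|_*^2\leq4Q(u')+\frac12\|u''\|_{L^2}^2\leq4Q(u)+5|\int u|^2$.
\end{proof}

\subsection{Entropy and total curvature}
We combine Korevaar's test functions, \cite{K}, already used in \cite{CM2}, with a sum over translations. Averaging of this kind goes back to \cite{Si}; cf.\ \cite{KS} for harmonic maps.

\begin{proof}[Proof of \eqref{e:main1}]
Let $\phi_1,\dots,\phi_{32}$ be Lipschitz with $\int\phi_i^2=1$, and suppose that at most two of them are nonzero at any point. For any normal field $u$, the Cauchy-Schwarz inequality on $\{\phi_i\neq0\}$ gives $\sum_{i,j}(\int\langle\phi_iE_j^\perp,u\rangle)^2\leq2\|u\|_{L^2}^2$. By stability, $-Q$ is at most the squared norm of the projection to $\cU$. Thus \eqref{e:Qphi} gives
\begin{align*}
(N-2)\sum_i\Big(\tfrac12-\int|\nabla\phi_i|^2\Big)=-\sum_{i,j}Q(\phi_iE_j^\perp)\leq2(N+1)\leq8(N-2)\,.
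\end{align*}
Therefore $\int|\nabla\phi_i|^2\geq\frac14$ for some $i$.

Let $\hat\Sigma$ be $\Sigma$ or, if $\Sigma$ is non-orientable, its orientation cover. It has genus at most $\gamma$, so it has a branched conformal map to $\mathbf S^2$ of degree at most $1+\gamma$. Push the Gaussian measure forward by this map. By the decomposition theorem of \cite{GNY}, for any finite non-atomic measure on $\mathbf S^2$ there are $32$ annuli $\{r_i\leq d(z_i,\cdot)<R_i\}$, each with a fraction at least $c$ of the mass, whose doubles $\{r_i/2\leq d(z_i,\cdot)<2R_i\}$ are disjoint. Their linear cutoff functions have Dirichlet energy at most $C$.

Pull these functions back to $\hat\Sigma$, take the maximum over the fibers of $\hat\Sigma\to\Sigma$, and normalize. By conformal invariance of the energy and $\e^{-f}\leq1$, we get functions $\phi_i$ as above with $\int|\nabla\phi_i|^2\leq C(1+\gamma)/\lambda$.
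\end{proof}

The next lemma is a Gaussian version of Ilmanen's local Gauss-Bonnet estimate, \cite{I}.

\begin{Lem}\label{l:GB}
We have $\int|A|^2\,\e^{-f}dv\leq C(\gamma+\lambda)$. Consequently,
\begin{align}\label{e:kappa}
\kappa\equiv\int(1+|A|^2)\leq C\,\frac{1+\gamma}{\lambda}\,.
\end{align}
\end{Lem}

\begin{proof}
Let $s$ be a regular value of $f$ and suppose that $\Sigma_s=\{f\leq s\}$ has $n_s$ boundary circles. Then $-\chi(\Sigma_s)\leq2\gamma+n_s$. Fenchel's theorem gives $2\pi n_s\leq\oint(|k_g|+|A|)$, and the geodesic curvature satisfies $|k_g|\leq|\Hess f|/|\nabla f|$. By Gauss-Bonnet,
\begin{align*}
-\int_{\Sigma_s}K\,dv\leq4\pi\gamma+\oint_{\partial\Sigma_s}\left(2|k_g|+|A|\right)\,.
\end{align*}
Multiply by $\e^{-s}$ and integrate over $s>0$. The coarea formula gives
\begin{align*}
-\int K\,\e^{-f}dv\leq4\pi\gamma+C\int(1+|x||A|)\,\e^{-f}dv\,.
\end{align*}
Since $|A|^2=|\bH|^2-2K$, the first claim follows by absorption. The second then follows from \eqref{e:main1}.
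\end{proof}

\section{The Hodge Laplacian}\label{s:forms}

Identify one-forms and vector fields. Put $\delta\xi=-\dv\xi+\langle\xi,\nabla f\rangle$ and $\cD\xi=(d\xi,\delta\xi)$. For a parameter $R\geq3$, set
\begin{align}
\omega=R^2+|x|^2\,,\qquad\tom=\omega-2K\,.
\end{align}
Note that $\frac34\omega+|A|^2\leq\tom\leq\omega+|A|^2$. Constants will not depend on $R$ unless this is shown.

\begin{Pro}\label{p:forms}
On a subspace of codimension at most $C(R)\,(\gamma+\lambda)$ in the smooth one-forms,
\begin{align}\label{e:forms}
\int|\xi|^2\leq C_1\int\frac{|\cD\xi|^2+|x^\perp|^2\,|\xi|^2}{\omega}\,,
\end{align}
where $C_1$ is universal.
\end{Pro}

The starting point is an identity of Rellich type.

\begin{Lem}\label{l:rellich}
Every one-form $\xi$ satisfies
\begin{align}
\left|\int\frac{A^x(\xi,\xi)+\frac14|x|^2|\xi|^2}{\omega}\right|\leq C\int\left(\frac{|\xi|\,|\cD\xi|}{\sqrt\omega}+\frac{|\xi|^2}{\omega}\right)\,.
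\end{align}
\end{Lem}

\begin{proof}
The tensor $S=\xi\otimes\xi-\frac12|\xi|^2g$ is trace-free and satisfies
\begin{align*}
\e^{f}\dv(\e^{-f}S)&=-(\delta\xi)\,\xi+d\xi(\xi,\cdot)+\tfrac14|\xi|^2x^T\,,\\
\langle S,A^x\rangle&=A^x(\xi,\xi)+\tfrac14|x^\perp|^2|\xi|^2\,.
\end{align*}
Pair the first line with $x^T/\omega$ and integrate by parts, using that $\nabla(x^T/\omega)=(g+A^x)/\omega-2\,x^T\otimes x^T/\omega^2$.
\end{proof}

\subsection{A measure controlled by the genus}
To use Lemma \ref{l:rellich}, we must control $A$ far from the origin, where Lemma \ref{l:GB} says little. We adapt the conformal factor from Chern's proof of the Bernstein theorem, \cite{Ch}.

\begin{Lem}\label{l:mu}
There are a Lipschitz function $0\leq u\leq\log2$, a vector field $Z$ with $|Z|\leq C\sqrt\omega$, and a measure $\mu\geq0$ with $\mu(\Sigma)\leq C(\gamma+\lambda)$ so that
\begin{align}\label{e:mu}
\Delta u+\dv Z-K\leq\mu
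\end{align}
as distributions. Moreover, for every Lipschitz $\psi\geq0$,
\begin{align}\label{e:trace}
\int\psi\,d\mu\leq C\int\left(\sqrt{\tom}\,|\nabla\psi|+\tom\,\psi\right)dv\,.
\end{align}
\end{Lem}

\begin{proof}
Let $r=|x|$ and $p=|x^\perp|$. Where $p>0$, put $\nn=x^\perp/p$ and $a=A^{\nn}$. Then $\tr a=-p/2$ and $\nabla p=-a(x^T)$. Since $A-a\,\nn$ is trace-free, $K\leq\det a$.

Kato's inequality and $Lx^\perp=x^\perp$ give $\cL p\geq\frac12p-|a|^2p$ as distributions. Set $W=\nabla p-\frac p2x^T$. Using $\dv x^T=2-\frac12p^2$ and the Cayley-Hamilton theorem, we get
\begin{align*}
\dv W\geq-\tfrac p2+2p\det a\,,\qquad\langle W,\nabla p\rangle=-(r^2-p^2)\det a\,.
\end{align*}
Therefore, where $r>0$,
\begin{align*}
\dv\frac{W}{r+p}&\geq\det a-\frac{p^2}{2r(r+p)}-\frac{\langle\nabla p,\nabla r\rangle}{(r+p)^2}\,,\\
\dv\frac{p\,\nabla r}{r(r+p)}&=\frac{\langle\nabla p,\nabla r\rangle}{(r+p)^2}+\frac{p\,\Delta r}{r(r+p)}+\left(\frac1{(r+p)^2}-\frac1{r^2}\right)|\nabla r|^2\,.
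\end{align*}
Let $Y$ be the sum of the two fields on the left. Since $|\Delta r|\leq C(1+p^2)/r$ and $p\leq r$,
\begin{align*}
\dv Y\geq K-C\left(p^2r^{-2}+r^{-4}\right)\,.
\end{align*}
For $r\geq1$ we also have $|Y|\leq C(r+|A|)$ and $|Y-\nabla\log(1+p/r)|\leq Cr$.

Fix a radial cutoff $\zeta$ that is $0$ on $B_1$ and $1$ outside $B_2$. Put $u=\zeta\log(1+p/r)$, $Z=\zeta Y-\nabla u$ and
\begin{align*}
\mu=\dv(\zeta Y)-K+C\left(\frac{p^2}{8+r^2}+\frac1{(8+r^2)^2}+|A|^2\,\mathbf 1_{B_2}\right)\,.
\end{align*}
For $C$ large this is a nonnegative distribution, and hence a measure. It satisfies \eqref{e:mu} by definition and \eqref{e:trace} by integration by parts. Finally,
\begin{align*}
\Delta\log(8+r^2)=\frac{32+4p^2}{(8+r^2)^2}-\frac{p^2}{8+r^2}\leq\frac{32}{(8+r^2)^2}-\frac{p^2}{2(8+r^2)}\,.
\end{align*}
Integrating this and using quadratic area growth bounds the integrals of $p^2/(8+r^2)$ and $(8+r^2)^{-2}$ with respect to $dv$ by $C\lambda$. Gauss-Bonnet and Lemma \ref{l:GB} now give the bound for $\mu(\Sigma)$.
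\end{proof}

For a one-form $\eta$, put $I(\eta)=\int(|\nabla\eta|^2+\tom|\eta|^2)\,dv$.

\begin{Lem}\label{l:garding}
Every smooth one-form $\eta$ satisfies
\begin{align}
I(\eta)\leq C\int\left(|d\eta|^2+|\dv\eta|^2+\omega|\eta|^2\right)dv+C\int|\eta|^2\,d\mu\,.
\end{align}
\end{Lem}

\begin{proof}
Let $\hat g=\e^{2u}g$ and $\psi=|\eta|_{\hat g}=\e^{-u}|\eta|$. The Bochner formula for $\hat g$ reads
\begin{align*}
\int\e^{-2u}\left(|d\eta|^2+|\dv\eta|^2\right)dv=\hat I+\int\left(K\psi^2+\langle\nabla u,\nabla\psi^2\rangle\right)dv\,,
\end{align*}
where $\hat I=\int|\nabla^{\hat g}\eta|_{\hat g}^2\,dv_{\hat g}$. In this form it holds for Lipschitz $u$ by approximation. By \eqref{e:mu}, the last integral is at least $-\int\psi^2d\mu-\int\langle Z,\nabla\psi^2\rangle\,dv$. Since $\int|\nabla\psi|^2dv\leq\hat I$, absorption bounds $\hat I$ by the right side of the claim.

Next, test \eqref{e:mu} with $\e^{-u}\psi^2$ to get
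\begin{align*}
\int\e^{-u}\psi^2\left(|\nabla u|^2-K\right)dv\leq\int\psi^2d\mu+\int\e^{-u}\left(2\psi\langle\nabla\psi,\nabla u+Z\rangle-\psi^2\langle\nabla u,Z\rangle\right)dv\,.
\end{align*}
Since $-2K\geq|A|^2-\omega$, it follows that
\begin{align*}
\int\psi^2\left(|\nabla u|^2+|A|^2\right)dv\leq C\Big(\hat I+\int\omega\,\psi^2dv+\int\psi^2d\mu\Big)\,.
\end{align*}
This proves the lemma because $\int|\nabla\eta|^2dv\leq C\hat I+C\int|\nabla u|^2\psi^2dv$.
\end{proof}

\subsection{Counting}
We remove the $\mu$ term in Lemma \ref{l:garding} by the Birman-Schwinger method. As in index estimates for minimal surfaces, \cite{T}, \cite{EM}, we use a metric built from the Gauss map. Let $\tilde g=\tom\,g$, with area element $d\tilde v$, gradient $\tilde\nabla$ and Laplacian $\tilde\Delta$.

\begin{Lem}\label{l:FK}
If $U\subset\Sigma$ is open and $\tilde v(U)\leq c$, then for all $\psi\in W^{1,2}_0(U)$
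\begin{align*}
\int\psi^2\,d\tilde v\leq C\,\tilde v(U)\int|\nabla\psi|^2\,dv\,.
\end{align*}
\end{Lem}

\begin{proof}
We may assume that $U$ is smooth. Let $h\geq0$ be a first Dirichlet eigenfunction of $\tilde\Delta$ on $U$, extended by zero, with eigenvalue $\ell$. Suppose that its maximum is at $z_0$, and let $x_0$ and $P_0$ be the values of $x$ and $P$ there. On pairs consisting of a vector and a symmetric matrix, define
\begin{align*}
\|(V,B)\|^2=\omega(z_0)|V|^2+|B|^2+\langle V,Bx_0\rangle\,.
\end{align*}
The last term is at most half the sum of the others in absolute value, so this is a Euclidean norm. Put $\Psi=(x-x_0,P-P_0)$ and $\rho=\|\Psi\|^2$. Where $\rho\leq1$, the Gauss equation in \eqref{e:gauss} gives for each unit tangent vector $e$
\begin{align*}
\|d\Psi(e)\|^2=\omega(z_0)+2A^2(e,e)+\langle A(e,e),x_0\rangle=\tom\,\big(1+O(\sqrt\rho)\big)\,.
\end{align*}
The Codazzi equation and \eqref{e:basic} give $|\Delta P|\leq C(|x||A|+|A|^2)$, so $\|\Delta\Psi\|\leq C\tom$ on the same set. Hence
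\begin{align*}
\tilde\Delta\rho\geq4-C\sqrt\rho\,,\qquad|\tilde\nabla\rho|^2\leq4\rho\,(1+C\sqrt\rho)\,.
\end{align*}

Let $r=\min\{r_0,\ell^{-1/2}\}$ with $r_0$ small and universal, and set $\sigma=\log(\rho/r^2)+\sqrt\rho/r$. Then $\tilde\Delta\sigma\geq(2r\sqrt\rho)^{-1}$ on $\{0<\rho\leq r^2\}$. In addition, $\tilde\Delta\sigma$ has an atom of mass $4\pi$ at each of the finitely many zeros of $\rho$.

Fix a smooth convex function $\theta$ that vanishes on $(-\infty,0]$ and has $\theta'=1$ on $[1,\infty)$. The function $\Theta=\theta(-\sigma)\geq0$ is supported in $\{\rho<r^2\}$. Where $-1\leq\sigma\leq0$, we have $|\tilde\nabla\sigma|^2\leq Cr^{-2}$. Where $\sigma<-1$, we have $\Theta\leq2\log(r/\sqrt\rho)\leq C+r/(2\sqrt\rho)$. Thus
\begin{align*}
(\tilde\Delta+r^{-2})\,\Theta\leq-4\pi\,\delta_{z_0}+Cr^{-2}\,.
\end{align*}
Since $(\tilde\Delta+r^{-2})h\geq0$ weakly, pairing with $h$ gives
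\begin{align*}
4\pi\,h(z_0)\leq Cr^{-2}\int h\,d\tilde v\leq Cr^{-2}\,\tilde v(U)\,h(z_0)\,.
\end{align*}
If $\tilde v(U)$ is small, this forces $r<r_0$, and so $\ell^{-1}\leq C\,\tilde v(U)$.
\end{proof}

\begin{Lem}\label{l:BS}
Let $\mu'\geq0$ be a measure satisfying \eqref{e:trace} and let $\epsilon>0$. Then $\int|\eta|^2d\mu'\leq\epsilon\,I(\eta)$ on a subspace of codimension at most $C\epsilon^{-2}\mu'(\Sigma)$.
\end{Lem}

\begin{proof}
Let $\cG=\cG(z,\cdot)>0$ be the Green's function of $-\Delta+\tom$. Then $\int\cG\,d\tilde v=1$, so $m(t)=\tilde v(\{\cG>t\})\leq1/t$. Testing the equation for $\cG$ with $\psi=\min\{(\cG-t)_+,s\}$ gives $\int|\nabla\psi|^2dv\leq s$. For $t\geq1/c$, Lemma \ref{l:FK} then gives $s^2\,m(t+s)\leq Cs\,m(t)$. Taking $s=2C$ shows that $m$ decays exponentially. Hence $\int\cG^2(1+\cG)^2\,d\tilde v\leq C$.

Testing with $\cG/(1+\cG)$ gives $\int|\nabla\cG|^2(1+\cG)^{-2}dv\leq1$. Now apply \eqref{e:trace} to the truncations of $\cG^2$ and use the Cauchy-Schwarz inequality. We get $\int\cG^2d\mu'\leq C$, uniformly in $z$.

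By \eqref{e:trace}, restriction is a bounded map $\iota$ from the one-forms, completed in the norm $I^{1/2}$, to $L^2(\mu')$. The kernel of $\iota\iota^*$ is the Green's kernel of $\nabla^*\nabla+\tom$. By Kato's inequality its pointwise operator norm is at most $\cG$. The squares of the eigenvalues of $\iota^*\iota$ therefore sum to at most $2\iint\cG^2\,d\mu'\,d\mu'\leq C\mu'(\Sigma)$. Take the orthogonal complement of the eigenspaces with eigenvalue above $\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:forms}]
Put $\eta=(4\pi\lambda\,\omega\,\e^{f})^{-1/2}\,\xi$ and
\begin{align*}
a_0=\int|\xi|^2\,,\qquad a_1=\int\frac{|\cD\xi|^2}{\omega}\,,\qquad a_2=\int\frac{|x^\perp|^2|\xi|^2}{\omega}\,.
\end{align*}
Lemma \ref{l:garding} gives $I(\eta)\leq C(a_0+a_1)+C\int|\eta|^2d\mu$. Apply Lemma \ref{l:BS} to $\mu'=\mu+\mathbf 1_{B_s}dv$, where $s\geq1$ and $\epsilon$ is small. On a subspace of codimension at most $C\epsilon^{-2}(\gamma+s^2\lambda)$, we get
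\begin{align*}
I(\eta)\leq C(a_0+a_1)\,,\qquad\int|\eta|^2dv\leq s^{-2}a_0+\epsilon\,I(\eta)\,.
\end{align*}
Since $|A^x|\leq|A||x^\perp|$ and $\omega=R^2+|x|^2$, Lemma \ref{l:rellich} gives
\begin{align*}
a_0\leq4\sqrt{I(\eta)\,a_2}+C\sqrt{a_0\,a_1}+(C+R^2)\int|\eta|^2dv\,.
\end{align*}
Choose $s$ and $\epsilon$, depending only on $R$, so that the last term is at most $\frac14(a_0+a_1)$. Absorption gives $a_0\leq C_1(a_1+a_2)$ with $C_1$ independent of $R$.
\end{proof}

\section{Two families of variations}\label{s:var}

Let $X$ be a vector space, $Y$ a Euclidean space with orthonormal basis $V_j$, and $q$ a symmetric bilinear form on $X\otimes Y$. Its \emph{partial trace} and \emph{partial transpose} are the symmetric forms on $X$ and $X\otimes Y$ given by
\begin{align}
(\Tr q)(\phi)=\sum_jq(\phi\otimes V_j)\,,\qquad q^\flat(\phi\otimes V,\phi'\otimes V')=q(\phi\otimes V',\phi'\otimes V)\,.
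\end{align}
The form $q^\flat$ does not depend on the inner product of $Y$.

Write $\RR^{N+1}=\RR E_0\oplus\RR^N$ and $y=R\,E_0+x$, so that $|y|^2=\omega$. In this section, $\perp$ denotes projection from $\RR^{N+1}$ to the normal space of $\Sigma$ \emph{in $\RR^N$}, and $\parallel$ denotes projection to its complement $T\Sigma\oplus\RR E_0$. Let $O_0$ be the identity and $O_1$ the reflection $V\mapsto V-2\langle y,V\rangle\,y/\omega$. For $\tau\in\{0,1\}$ and $M=\sum_i\phi_i\otimes V_i\in\cE\otimes\RR^{N+1}$, set
\begin{align}
s_\tau(M)=\sum_i\phi_i\,O_\tau V_i\,,\qquad u_\tau(M)=s_\tau(M)^\perp\,,\qquad q_\tau(M)=Q(u_\tau(M))\,.
\end{align}
Put $c_\tau=\tau\,(2\omega^{-1}-8\omega^{-2})$ and note that $c_\tau\geq\tau/\omega$.

\begin{Lem}\label{l:flat}
If $\phi\in\cE$, then
\begin{align}\label{e:sumq}
\sum_{j=0}^Nq_\tau(\phi\otimes E_j)=-\int c_\tau\,|x^\perp|^2\phi^2\,.
\end{align}
If $s_\tau(M)^\parallel=\xi+hE_0$ with $\xi$ tangent, then, for a universal $C_2$,
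\begin{align}\label{e:flat}
q_\tau^\flat(M)\leq C_2\int\left(|\xi|^2+h^2\right)-\frac12\int\left(|\cD\xi|^2+|\nabla h|^2\right)\,.
\end{align}
\end{Lem}

\begin{proof}
Differentiation shows that the sections $O_\tau V$ are parallel for the metric connection
\begin{align*}
D_es=\partial_es+\frac{2\tau}{\omega}\left(\langle e,s\rangle\,y-\langle y,s\rangle\,e\right)\,.
\end{align*}
On the normal bundle, $D$ induces $\nabla^\perp$. Let $\hat\nabla$ be the connection it induces on $T\Sigma\oplus\RR E_0$. Its off-diagonal part is
\begin{align*}
\hat A_e(\xi+hE_0)=A(e,\xi)+\frac{2\tau}{\omega}\,\langle e,\xi\rangle\,x^\perp\,.
\end{align*}
Thus $\nabla^\perp s^\perp=(Ds)^\perp-\hat As^\parallel$ and $\hat\nabla s^\parallel=(Ds)^\parallel+\hat A^*s^\perp$ for every section $s$. Since $\tr A=-\frac12x^\perp$, each normal vector $w$ satisfies $|\hat A^*w|^2=|A^w|^2-c_\tau\langle x,w\rangle^2$. Hence
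\begin{align}\label{e:Qhat}
Q(w)=\int|\nabla^\perp w|^2-|\hat A^*w|^2-\tfrac12|w|^2-c_\tau\langle x,w\rangle^2\,.
\end{align}
Sum this over $w=\phi\,(O_\tau E_j)^\perp$. The first two terms give $(N-2)|\nabla\phi|^2+\phi^2|\hat A|^2$ and $-\phi^2|\hat A|^2$. Since $\int|\nabla\phi|^2=\frac12\int\phi^2$, we get \eqref{e:sumq}.

Now let $s=s_\tau(M)$ and $W_i=O_\tau V_i$, so that $Ds=\sum_id\phi_i\,W_i$. By definition, $q_\tau^\flat(M)=\sum_{i,k}Q(\phi_iW_k^\perp,\phi_kW_i^\perp)$. Expanding with \eqref{e:Qhat} gives
\begin{align*}
q_\tau^\flat(M)=\int\Big(&|(Ds)^\perp|^2-2\langle\hat A^*s^\perp,(Ds)^\parallel\rangle+|\hat As^\parallel|^2\\
&-|\hat A^*s^\perp|^2-\tfrac12|s^\perp|^2-c_\tau\langle x,s^\perp\rangle^2\Big)\,.
\end{align*}
The $\phi_i$ are eigenfunctions, so $\int|Ds|^2=\frac12\int|s|^2$. Subtracting this and completing the square, we find
\begin{align}\label{e:flat2}
q_\tau^\flat(M)=\int-|\hat\nabla s^\parallel|^2+|\hat As^\parallel|^2+\tfrac12|s^\parallel|^2-c_\tau\langle x,s^\perp\rangle^2\,.
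\end{align}
The formulas for $D$ and $\hat A$ give
\begin{align*}
|\hat\nabla s^\parallel|^2-|\hat As^\parallel|^2&=|\nabla\xi|^2-A^2(\xi,\xi)+|\nabla h|^2+O(|s^\parallel|^2)\\
&\quad+\frac{4\tau}{\omega}\Big(\langle\nabla_\xi\xi,x^T\rangle-A^x(\xi,\xi)-\langle y,s^\parallel\rangle\dv\xi+R\,\langle\xi,\nabla h\rangle\Big)\,.
\end{align*}
By \eqref{e:gauss}, $Kg+\Hess f=\frac12g-A^2$. The weighted Bochner formula is therefore $\int(|\nabla\xi|^2-A^2(\xi,\xi))=\int(|\cD\xi|^2-\frac12|\xi|^2)$.

We claim that the integral of each of the four terms in the second line is at most $C\int|s^\parallel|\,(|s^\parallel|+|\cD\xi|+|\nabla h|)$ in absolute value. For the first, write $\langle\nabla_\xi\xi,x^T\rangle=d\xi(\xi,x^T)+\frac12\langle x^T,\nabla|\xi|^2\rangle$ and integrate by parts, using $|\delta(x^T/\omega)|\leq C$. For the second, use Lemma \ref{l:rellich}. For the third, use $|\dv\xi|\leq|\delta\xi|+\sqrt\omega\,|\xi|$. The fourth is immediate from $R\leq\omega$. Now \eqref{e:flat} follows from \eqref{e:flat2} by absorption.
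\end{proof}

\emph{Fix a universal $R\geq3$ with $R^2\geq2\,C_1C_2$.} From now on, constants may depend on it.

Let $Y=Y_0\oplus Y_1$ be the orthogonal sum of two copies of $\RR^{N+1}$. Give $Y_0$ the standard inner product, and give $Y_1$ the one that makes $\sqrt{7/8}\,E_0,E_1,\dots,E_N$ orthonormal. For $M=M_0+M_1\in\cE\otimes Y$, define
\begin{align}
q(M)=q_0(M_0)+q_1(M_1)\,.
\end{align}
The two summands of $Y$ do not interact in $q$, so $q^\flat(M)=q_0^\flat(M_0)+q_1^\flat(M_1)$. The purpose of the factor $\sqrt{7/8}$ is to produce the gradient term below.

\begin{Pro}\label{p:q}
Every $\phi\in\cE$ satisfies
\begin{align}\label{e:neg}
-(\Tr q)(\phi)\geq\frac13\int|x^\perp|^2\left(\frac{\phi^2}{\omega}+\frac{|\nabla\phi|^2}{\omega^2}\right)\,.
\end{align}
Moreover, there is a form $\Omega\geq0$ on $\cE\otimes Y$ with $\Tr\Omega\leq-C\,\Tr q$ so that $q^\flat\leq\Omega$ on a subspace of codimension at most $C(1+\gamma)$.
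\end{Pro}

\begin{proof}
Since $(O_1E_0)^\perp=-2R\,x^\perp/\omega$, equations \eqref{e:sumq} and \eqref{e:Qphi} give
\begin{align*}
-(\Tr q)(\phi)&=\int c_1|x^\perp|^2\phi^2+\frac{R^2}{2}\,Q\Big(\frac\phi\omega\,x^\perp\Big)\\
&\geq\frac12\int|x^\perp|^2\left(\frac{\phi^2}{\omega}+R^2\,\Big|\nabla\frac\phi\omega\Big|^2\right)\,.
\end{align*}
Now \eqref{e:neg} follows from $\omega^{-2}|\nabla\phi|^2\leq2|\nabla(\phi/\omega)|^2+8\,\omega^{-3}\phi^2$ and $\omega\geq R^2\geq9$.

Write $s_\tau(M_\tau)^\parallel=\xi_\tau+h_\tau E_0$ and put
\begin{align*}
\Omega(M)=C_1C_2\int\frac{|x^\perp|^2}{\omega}\left(|\xi_0|^2+|\xi_1|^2\right)\,.
\end{align*}
The tangent space has dimension two, so $(\Tr\Omega)(\phi)\leq4C_1C_2\int|x^\perp|^2\phi^2/\omega$. Require that $\xi_0$ and $\xi_1$ lie in the subspace from Proposition \ref{p:forms}. Require also that $h_0$ and $h_1$ be orthogonal to the eigenfunctions of $-\cL$ with eigenvalue at most $2C_2$. By \eqref{e:count} and \eqref{e:main1}, these are at most $C(1+\gamma)$ linear conditions on $M$. Under them, \eqref{e:flat}, \eqref{e:forms} and the choice of $R$ give $q^\flat(M)\leq\Omega(M)$.
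\end{proof}

\section{Translations}\label{s:trans}

For $\phi\in\cE$, let $\Phi_\phi$ be the $N\times N$ matrix-valued function given by $\Phi_\phi V=A(\nabla\phi,V^T)$. By \eqref{e:basic} and the Leibniz rule,
\begin{align}\label{e:Lphi}
L(\phi\,V^\perp)=-2\,\Phi_\phi V\,.
\end{align}
Define nonnegative forms on $\cE\otimes Y$ by
\begin{align}
G(M)=\tfrac14\,\|Lu_0(M_0)\|_*^2\,,\qquad J(M)=2\,\Big|\int u_0(M_0)\Big|^2+2\,\Big|\int u_1(M_1)\Big|^2\,.
\end{align}
Applying Lemma \ref{l:stab} to $u_0$ and to $u_1$ shows that
\begin{align}\label{e:eight}
q+J-G\geq0\ \text{ on a subspace of codimension at most $8$.}
\end{align}
Set $b=\Tr G-\Tr q$. By \eqref{e:neg}, this is a positive definite form on $\cE$. By \eqref{e:Lphi}, $(\Tr G)(\phi)=\|\Phi_\phi\|_*^2$. Hence every Lipschitz matrix-valued function $B$ satisfies
\begin{align}\label{e:dual}
\Big|\int\langle\Phi_\phi,B\rangle\Big|\leq\sqrt{b(\phi)}\;\|B\|_\cH\,.
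\end{align}
Since $\Phi_\phi=\Phi_\phi P$, we may replace $B$ by $BP$ on the right.

\begin{Lem}\label{l:dilute}
As forms on $\cE\otimes Y$, we have $G\leq4\;b\otimes\langle\cdot,\cdot\rangle_Y$.
\end{Lem}

\begin{proof}
Write $M_0=\sum_{j=0}^N\phi_j\otimes E_j$ and recall that $E_0^\perp=0$. For $w:\Sigma\to\RR^N$, \eqref{e:dual} gives
\begin{align*}
\sum_{j\geq1}\int\langle\Phi_{\phi_j}E_j,w\rangle\leq\sum_{j\geq1}\sqrt{b(\phi_j)}\;\|w\otimes PE_j\|_\cH\leq\Big(\sum_jb(\phi_j)\Big)^{\frac12}\|w\otimes P\|_\cH\,.
\end{align*}
Since $|P|^2=2$ and $|dP|^2=2|A|^2$, we have $\|w\otimes P\|_\cH\leq2\|w\|_\cH$.
\end{proof}

The goal of this section is to show that $J$, which accounts for the translations, is negligible on most of $\cE$. Recall that $\kappa\geq1$ was defined in \eqref{e:kappa}.

\begin{Pro}\label{p:J}
There is a subspace $X\subset\cE$ of codimension at most $C\kappa$ on which $\Tr J\leq\frac12\,b$.
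\end{Pro}

We will use an approximate projection onto the space of dimension at most two in which $\Phi_\phi$ takes its values. Let $e_1,e_2$ be an orthonormal frame and $A_k$ the matrix $V\mapsto A(e_k,V^T)$. Where $A\neq0$, define a symmetric operator on matrices by
\begin{align}
\Pi B=\frac{2}{|A|^2}\sum_k\langle A_k,B\rangle\,A_k\,.
\end{align}
We have $\langle A_k,A_l\rangle=A^2_{kl}$, and by \eqref{e:gauss} the trace-free part of $A^2$ has norm at most $\frac12|x^\perp||A|$. Therefore
\begin{align}\label{e:almost}
|A_k-\Pi A_k|\leq|x^\perp|\,.
\end{align}
All norms of $\Pi$ below are Hilbert-Schmidt norms.

\begin{Lem}\label{l:Pi}
There is a Lipschitz function $0\leq\theta\leq1$, with compact support in $\{A\neq0\}$ and equal to $1$ where $|A|\geq1$, so that
\begin{align*}
\int|\nabla\theta|^2\leq C\,,\qquad\|\theta\,\Pi\|_\cH^2\leq C\kappa\,.
\end{align*}
\end{Lem}

\begin{proof}
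Work at a point where $A\neq0$, in a frame that is parallel at the point. Put $\varepsilon=(e_1-ie_2)/\sqrt2$ and $\alpha=A(\varepsilon,\cdot)$, so that $2|\alpha|^2=|A|^2$ and $2|\nabla\alpha|^2=|\nabla A|^2$. The Codazzi equation and \eqref{e:basic} give
\begin{align*}
\nabla_{\bar\varepsilon}\alpha=\tfrac12\nabla^\perp\tr A=\tfrac14A(x^T,\cdot)\,,\qquad\text{so}\quad|\nabla_{\bar\varepsilon}\alpha|\leq|x||\alpha|\,.
\end{align*}
Write $\nabla_\varepsilon\alpha=t\,\alpha+\beta$ with $\beta$ Hermitian orthogonal to $\alpha$, and set $E=|\beta|^2/|\alpha|^2$. Let $l=\log|A|$. Then $2\,\partial_\varepsilon l=t+O(|x|)$, and hence $|t|^2\geq2|\nabla l|^2-C|x||\nabla l|$. With Simons' inequality, this gives
\begin{align}\label{e:logA}
\cL\,l=\frac{|\nabla A|^2+\langle A,\cL A\rangle}{|A|^2}-2|\nabla l|^2\geq E-C|x||\nabla l|-C|A|^2\,.
\end{align}
The operator $\Pi$ is the sum of the Hermitian projections onto $\alpha$ and $\bar\alpha$. Thus $|\Pi|\leq2$ and $|d\Pi|^2\leq C(E+|x|^2+|A|^2)$, where the last term accounts for the difference between covariant and Euclidean derivatives.

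Let $\zeta=(2-|A|^{-1/\kappa})_+$. On $\{\zeta>0\}$ we have $\nabla\zeta=\zeta'\,\nabla l$ with $\zeta'=\kappa^{-1}|A|^{-1/\kappa}$. Multiply \eqref{e:logA} by $\zeta\leq2$, integrate by parts and absorb to get
\begin{align*}
\int_{\{\zeta>0\}}\left(\zeta E+\tfrac12\,\zeta'\,|\nabla l|^2\right)\leq C\kappa\int|x|^2|A|^{1/\kappa}+C\int|A|^2\leq C\kappa\,.
\end{align*}
The last step used $\int|x|^4\leq32$ and Jensen's inequality $\int|A|^{2/\kappa}\leq\kappa^{1/\kappa}\leq2$. Take $\theta=\min\{\zeta,1\}$. Since $\theta^2\leq\zeta$, and $\zeta'\leq2/\kappa$ on $\{\zeta>0\}$, both bounds follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:J}]
Put $T_\phi=\int\Phi_\phi$ and $S_\phi=\int\phi\;x^\perp\otimes y/\omega$. Pairing \eqref{e:Lphi} with translations gives $\int\phi\,V^\perp=-4\,T_\phi V$ for $V\in\RR^N$. In particular, the matrix $T_\phi$ is symmetric. The definition of $O_1$ now gives
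\begin{align}\label{e:TrJ}
(\Tr J)(\phi)\leq C\left(|T_\phi|^2+|S_\phi|^2\right)\,.
\end{align}
Split $T_\phi=T^1_\phi+T^2_\phi+T^3_\phi$, where
\begin{align*}
T^1_\phi=\int\theta\,\Pi\Phi_\phi\,,\qquad T^2_\phi=\int\theta\,(\Phi_\phi-\Pi\Phi_\phi)\,,\qquad T^3_\phi=\int(1-\theta)\,\Phi_\phi\,.
\end{align*}

For a sum of squares of linear functionals on $\cE$, the trace with respect to $b$ is the sum of their squared dual norms. We apply this to matrix entries. If $B$ runs through an orthonormal basis of constant matrices, then \eqref{e:dual} bounds the trace of $|T^1_\phi|^2$ by
\begin{align*}
\sum_B\|\theta\,\Pi B\|_\cH^2=\|\theta\,\Pi\|_\cH^2\leq C\kappa\,.
\end{align*}
Next, $\Phi_\phi=\sum_k(\partial_k\phi)A_k$. The Cauchy-Schwarz inequality, \eqref{e:neg} and \eqref{e:almost} bound the traces of $|T^2_\phi|^2$ and $|S_\phi|^2$ by, respectively,
\begin{align*}
3\int\frac{\theta^2\,\omega^2}{|x^\perp|^2}\sum_k|A_k-\Pi A_k|^2\leq6\int\omega^2\leq C\qquad\text{and}\qquad3\int\frac{|x^\perp\otimes y|^2}{|x^\perp|^2\,\omega}=3\,.
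\end{align*}
Thus, for $0<\epsilon<1$, there is a subspace of codimension at most $C\kappa/\epsilon$ on which
\begin{align}\label{e:T12}
|T^1_\phi|^2+|T^2_\phi|^2+|S_\phi|^2\leq\epsilon\,b(\phi)\,.
\end{align}

For $T^3$, consider the quadratic form $V\mapsto\|(1-\theta)PV\|_\cH^2$ on $\RR^N$. Its trace is at most $C$, because $\int|\nabla\theta|^2\leq C$ and $|A|\leq1$ where $\theta\neq1$. So it is at most $\epsilon|V|^2$ on the orthogonal complement of a subspace $W$ of dimension at most $C/\epsilon$. Let $\pi$ be the projection to that complement and take $B=T^3_\phi\,\pi$. The rows of $B$ are orthogonal to $W$, so \eqref{e:dual} gives
\begin{align*}
|B|^2=\int\langle\Phi_\phi,(1-\theta)BP\rangle\leq\sqrt{\epsilon\,b(\phi)}\;|B|\,.
\end{align*}
Together with \eqref{e:T12}, this gives $|T_\phi\,\pi|^2\leq C\epsilon\,b(\phi)$.

Finally, require the $W\times W$ block of $T_\phi$ to vanish. This is at most $C\epsilon^{-2}$ further linear conditions on $\phi$. By symmetry of $T_\phi$, we then have $|T_\phi|^2\leq2\,|T_\phi\,\pi|^2$. The proposition follows from \eqref{e:TrJ} with a small universal $\epsilon$.
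\end{proof}

\section{Proof of Theorem \ref{t:main}}

What remains is linear algebra. The partial transpose is familiar from quantum information theory, \cite{P}, and the normalization by a determinant below is in the spirit of operator scaling, \cite{G}.

\begin{Lem}\label{l:alg}
Let $X$ have dimension $d$ and let $Y$ be a finite dimensional Euclidean space. Let $q,G,J,\Omega$ be symmetric forms on $X\otimes Y$ with $G,J,\Omega\geq0$ and $\Tr q\leq0$. Suppose that $b=\Tr G-\Tr q$ is positive definite and that, for some $\Lambda\geq1$:
\begin{enumerate}
\item $\Tr J\leq\frac12b$, $\ \Tr\Omega\leq\Lambda\,b$ and $G\leq\Lambda\;b\otimes\langle\cdot,\cdot\rangle_Y$.
\item $q+J-G\geq0$ on a subspace of codimension at most $n_1$.
\item $q^\flat\leq\Omega$ on a subspace of codimension at most $n_2$.
\end{enumerate}
Then $d\leq28\,\Lambda\,n_1+12\sqrt{n_1n_2}$.
\end{Lem}

\begin{proof}
We first choose an inner product on $X$. Put $q'=q+J-G$ and consider the nonempty closed set of forms $Z\geq0$ with $Z+q'\geq0$. On this set, $\Tr Z\geq-\Tr q'\geq\frac12b$. A bound for $\det\Tr Z$ therefore bounds $\Tr Z$, and hence $Z$. So $\det\Tr Z$ attains its minimum, at some $Z_0$.

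Give $X$ the inner product $\Tr Z_0$ and identify forms with matrices. Write $q'=q'_+-q'_-$ for the positive and negative parts, and let $\pi$ be the projection onto the negative eigenspaces. It has rank at most $n_1$. The form $q'_-$ is a competitor, so $\det\Tr q'_-\geq1$. On the other hand,
\begin{align*}
\tr q'_-=-\tr(q'\pi)\leq\tr(Z_0\,\pi)\leq\tr Z_0=d\,.
\end{align*}
By the arithmetic-geometric mean inequality, $\Tr q'_-$ is the identity $\mathbf 1$. We also have $b\leq2\cdot\mathbf 1$, and so $\Tr J\leq\mathbf 1$, $\tr\Omega\leq2\Lambda d$ and $G\leq2\Lambda$. It follows that $\tr(q\,\pi)\leq-d+2\Lambda n_1$. With $|q|$ the Hilbert-Schmidt norm, this gives
\begin{align}\label{e:lower}
d\leq2\Lambda\,n_1+\sqrt{n_1}\;|q|\,.
\end{align}

We now bound $|q|$ using $q^\flat$. View elements of $X\otimes Y$ as matrices with $d$ rows. Any $Z\geq0$ can be written as $Z(M)=\sum_a\langle m_a,M\rangle^2$. Then $\Tr Z=\sum_am_am_a^t$ and
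\begin{align*}
|Z^\flat(M)|=\Big|\sum_a\tr\left(M^tm_aM^tm_a\right)\Big|\leq\sum_a|M^tm_a|^2=\tr\left(M^t\,(\Tr Z)\,M\right)\,.
\end{align*}
Apply this to the two terms in $q=(q'_++G)-(q'_-+J)$. The second has partial trace at most $2\cdot\mathbf 1$, and so does the first since $\Tr q\leq0$. Thus all eigenvalues of $q^\flat$ lie in $[-4,4]$, and $\tr q^\flat=\tr q\geq-2d$.

By (3) and the min-max principle, the $(n_2+j)$-th largest eigenvalue of $q^\flat$ is at most the $j$-th largest eigenvalue of $\Omega$. So the positive eigenvalues of $q^\flat$ sum to at most $4n_2+2\Lambda d$. The absolute values of all its eigenvalues then sum to at most $8n_2+6\Lambda d$. The matrices $q$ and $q^\flat$ have the same entries in a different order, so
\begin{align*}
|q|^2=|q^\flat|^2\leq32\,n_2+24\,\Lambda\,d\,.
\end{align*}
Insert this in \eqref{e:lower} and use $\sqrt{24\Lambda n_1d}\leq\frac12d+12\Lambda n_1$.
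\end{proof}

\begin{proof}[Proof of \eqref{e:main2}]
Let $X\subset\cE$ be given by Proposition \ref{p:J}, and restrict $q$, $G$, $J$ and $\Omega$ to $X\otimes Y$. Propositions \ref{p:q} and \ref{p:J}, Lemma \ref{l:dilute} and \eqref{e:eight} give the hypotheses of Lemma \ref{l:alg}, with $\Lambda$ universal, $n_1=8$ and $n_2\leq C(1+\gamma)$. Hence
\begin{align*}
N\leq\dim X+C\kappa\leq C\sqrt{1+\gamma}+C\kappa\,.
\end{align*}
By \eqref{e:kappa} and $N\leq C\lambda$, we have $\kappa\leq C(1+\gamma)/N$. Therefore
\begin{align*}
N^2\leq CN\sqrt{1+\gamma}+C(1+\gamma)\,,
\end{align*}
and so $N\leq C\sqrt{1+\gamma}$.
\end{proof}

\end{document}
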